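\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,bm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Liouville theorems for ancient solutions]
{Liouville theorems for helical and periodic ancient solutions
to the 3D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koch, Nadirashvili, Seregin and \v Sver\'ak asked whether bounded ancient mild
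solutions to the 3D Navier--Stokes equations are constant. We answer this
question for all helical solutions, and for all axisymmetric solutions that are
periodic along the axis, with no assumption on $\Gamma=ru^\theta$. Both results
follow from a slightly supercritical criterion which needs no rotational
symmetry: a solution periodic in $x_3$ is constant if, for some $\beta<\frac12$,
$$
r\,\Big|\int_0^1u^r\dd x_3\Big|\le K\big(\ln\ln(100+r)\big)^{\beta}.
$$
In the two symmetric classes, boundedness can be relaxed to sublinear growth,
and this is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This note concerns the Liouville problem for ancient solutions to the
incompressible 3D Navier--Stokes equations
\begin{equation}\label{NS}
\partial_t\bm u+(\bm u\cdot\nabla)\bm u-\Delta\bm u+\nabla\Pi=0,\qquad
\nabla\cdot\bm u=0,\qquad (x,t)\in\R^3\times(-\infty,0).
\end{equation}
We show that a bounded solution which is periodic in one direction must be
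constant, provided that its mean radial velocity obeys a slightly supercritical
bound. For helical flows and for periodic axisymmetric flows this bound holds
automatically. We begin with the class of solutions.

\begin{defn}
A bounded, divergence-free field $\bm u$ on $\R^3\times(-\infty,0)$ is a
\emph{bounded ancient mild solution} if
$$
\bm u(t)=e^{(t-s)\Delta}\bm u(s)-\int_s^te^{(t-s')\Delta}\,\mathbb P
\dv(\bm u\otimes\bm u)(s')\dd s'\qquad\text{for all }s<t<0,
$$
where $\mathbb P$ is the Leray projection.
\end{defn}

Such a solution is smooth, all its derivatives are bounded, and it satisfies
\eqref{NS} with a pressure in $L^\infty(-\infty,0;BMO(\R^3))$; see
\cite[Section 4]{KNSS} and \cite[Chapter 6]{Ser}. Hence $\bm u$ extends to
$t=0$, $\nabla\Pi$ is bounded, and
\begin{equation}\label{logp}
|\Pi(x,t)-\Pi(0,t)|\le N\ln(2+|x|).
\end{equation}
Throughout, $N$ denotes a constant that may change from line to line.

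These solutions arise as limits of rescalings near a singularity. The question
whether they are all constant goes back to G.~Koch, N.~Nadirashvili, G.~Seregin
and V.~\v Sver\'ak \cite{KNSS} and to \cite{SS}, and it is open even in the
axisymmetric case. Write $x=(y,x_3)$ and $r=|y|$, and let $u^r,u^\theta,u^3$ be
the cylindrical components of $\bm u$. With $R_\vartheta$ the rotation about the
$x_3$-axis, $\bm u$ has the symmetry
\begin{equation}\label{sym}
\bm u(R_\vartheta x+h\vartheta\bm e_3,t)=R_\vartheta\bm u(x,t)
\qquad\text{for all }\vartheta\in\R
\end{equation}
with $h=0$ if it is \emph{axisymmetric}, and with some $h\ne0$ if it is
\emph{helical}. A helical field has period $2\pi|h|$ in $x_3$.

We recall what is known. In \cite{KNSS} the Liouville property was proved for
planar flows, for axisymmetric flows without swirl, and for axisymmetric flows
with
\begin{equation}
|\bm u|\le N r^{-1}.
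\end{equation}
Z.~Lei and Q.~Zhang \cite{LZ} treated axisymmetric flows with bounded
$\Gamma=ru^\theta$ and stream function in $BMO$. Z.~Lei, Q.~Zhang and N.~Zhao
\cite{LZZ} assumed instead that $\Gamma\in L^\infty_tL^p_x$ with $p<\infty$.
The result closest to ours is due to Z.~Lei, X.~Ren and Q.~Zhang \cite{LRZ}: an
axisymmetric solution which is periodic in $x_3$ is constant if
\begin{equation}\label{LRZ}
\sup|\Gamma|<\infty.
\end{equation}
For a bounded solution one only knows that $|\Gamma|\le Nr$, so \eqref{LRZ} is
a decay assumption on the swirl.

More is known for steady solutions. J.~Bang, C.~Gui, Y.~Wang and C.~Xie
\cite{BGWX} showed that a bounded steady solution, periodic in $x_3$, is constant
if $u^r$ or $u^\theta$ is independent of $\theta$, or if
\begin{equation}\label{BGWX}
ru^r\to0\qquad\text{as }r\to\infty.
\end{equation}
J.~Han, Y.~Wang and C.~Xie \cite{HWX} proved that bounded steady helical
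solutions are constant. These proofs rest on Saint-Venant estimates for the
Dirichlet integral. We refer to \cite{WY} for a recent account of the steady
problem. To our knowledge, the time-dependent helical problem and the periodic
axisymmetric problem without \eqref{LRZ} have remained open.

Our main tool comes from regularity theory. Building on X.~Pan \cite{Pan} and
G.~Seregin \cite{Ser2}, H.~Chen, T.-P.~Tsai and T.~Zhang \cite{CTZ} kept track
of the size of the drift in the De Giorgi--Nash--Moser method. If the scaled
drift grows like a small power of $\ln\ln\frac1R$, they obtain the modulus of
continuity $e^{-c|\ln r|^\tau}$ for $\Gamma$. This is weaker than H\"older
continuity, but it beats every power of $|\ln r|$. We use this idea at large
scales, for the drift obtained by averaging the flow over a period.

Let $B(R)\subset\R^2$ be the disc of radius $R$ about the origin, and let
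$Q(t_0,R)=B(R)\times(t_0-R^2,t_0)$. Fix $K>0$ and $0\le\beta<\frac12$, and put
$$
\kappa(r)=1+K\big(\ln\ln(100+r)\big)^\beta .
$$
We call a time-dependent field $v$ on $\R^2$ \emph{admissible} if it is smooth
and divergence free, it is bounded together with all its derivatives, and
\begin{equation}\label{adm}
|y\cdot v(y,t)|\le\kappa(|y|).
\end{equation}
We write $\cL=\partial_t+v\cdot\nabla-\Delta$. The key step is the following
proposition.

\begin{prop}\label{key}
Let $v$ be admissible and $0<\tau<1$. There is $N=N(v,K,\beta,\tau)$ such that
every bounded solution of $\cL\phi=0$ in $\R^2\times[t_0-T,t_0]$, $T\ge2$,
satisfies
\begin{equation}\label{keyest}
\|\nabla\phi(t_0)\|_{L^\infty}+\|\nabla^2\phi(t_0)\|_{L^\infty}
\le Ne^{-(\ln T)^\tau}\|\phi\|_{L^\infty}.
\end{equation}
The constant depends on $v$ only through the bounds for $v$ and its
derivatives.
\end{prop}

\textit{Remark.} The azimuthal part of $v$ need not decay. It may therefore be
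supercritical by a full power of the length scale, and \eqref{keyest} is still
uniform in $y$.

For a function $g$ of period $1$ in $x_3$, put $\T=\R/\mathbb Z$,
$\bar g=\int_\T g\dd x_3$ and $g'=g-\bar g$. We write $\bar{\bm u}=(v,w)$, where
$v$ is the horizontal part. Other periods reduce to this one by scaling.
Proposition \ref{key} leads to our main theorem.

\begin{thm}\label{thm1}
Let $\bm u$ be a bounded ancient mild solution of period $1$ in $x_3$. Assume
that for some $K>0$ and $0\le\beta<\frac12$,
\begin{equation}\label{hyp}
r\,|\overline{u^r}(y,t)|\le K\big(\ln\ln(100+r)\big)^\beta
\qquad\text{for all }y\in\R^2,\ t<0.
\end{equation}
Then $\bm u\equiv c\,\bm e_3$ for some constant $c$.
\end{thm}

Even for steady flows, \eqref{hyp} is weaker than \eqref{BGWX}. It involves only
the vertical mean of $u^r$, and it allows $r\overline{u^r}$ to be unbounded. The
next result is a corollary.

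\begin{thm}\label{thm2}
A bounded ancient mild solution is a constant multiple of $\bm e_3$ in each of
the following cases:
\begin{enumerate}
\item it is helical;
\item it is axisymmetric and periodic in $x_3$;
\item it is periodic in $x_3$, and $u^r$ or $u^\theta$ is independent of
$\theta$.
\end{enumerate}
\end{thm}

A one-parameter group of rigid motions consists of translations, screw motions
or rotations. Solutions invariant under translations are constant, by the planar
theorem of \cite{KNSS} and the Liouville theorem for the heat equation. So among
flows with a continuous symmetry, only the non-periodic axisymmetric case is
left. We do not settle that case, nor the periodic case without \eqref{hyp}.

In cases (1) and (2) the mean $\bar{\bm u}$ is axisymmetric. A separate and
shorter argument then gives the optimal growth condition.

\begin{thm}\label{thm3}
Let $(\bm u,\Pi)$ be a smooth solution of \eqref{NS} on
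$\R^2\times\T\times(-\infty,0)$ such that $\bar{\bm u}$ is axisymmetric. Assume
that the supremum of $|\nabla\bm u|+|\Pi|$ over $Q(0,R)\times\T$ grows at most
polynomially in $R$, and that
\begin{equation}\label{sub}
\lim_{R\to\infty}\frac1R\sup_{Q(0,R)\times\T}|\bm u|=0 .
\end{equation}
Then $\bm u\equiv c\,\bm e_3$ for some constant $c$.
\end{thm}

The rigid rotation $\bm u=r\bm e_\theta$, $\Pi=\frac12r^2$ satisfies \eqref{sym}
for every $h$. Thus \eqref{sub} cannot be relaxed to linear growth.

The proof of Theorem \ref{thm1} runs as follows. The mean vertical velocity and
the mean vertical vorticity solve equations of the form $\cL g=F$. The sources
are quadratic in $\bm u'$, so the dissipation controls them. All our energy
estimates lose powers of $\ln R$, and the gain in \eqref{keyest} absorbs these
losses. We use this gain twice: first to show that the energy in
$B(R)\times\T$ grows at most like a power of $\ln R$, and then to show that it
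tends to zero.

\section{Proof of Proposition \ref{key}}

Let $G(y,t;\xi,s)$, $s<t$, be the fundamental solution of $\cL$. Since
$\dv v=0$, it has integral one in $y$ and in $\xi$. After reversing time, it
solves in $(\xi,s)$ an equation of the same form with drift $-v$, and this
preserves admissibility.

The first lemma is Nash's logarithmic estimate \cite{Nash,FS}, with the
dependence on the drift made explicit as in \cite[Lemma 2.3]{CTZ}. That radial
test functions see only the radial part of the drift is a familiar observation;
compare \cite{NU,LRZ}.

\begin{lem}[lower bound for the fundamental solution]\label{lem21}
Let $v$ be smooth, divergence free and compactly supported in space, with
$|y\cdot v|\le k$ for a constant $k\ge1$. There is an absolute constant $N$ such
that
$$
G(y,t;\xi,s)\ge R^{-2}e^{-Nk^2}\qquad
\text{for }y,\xi\in B(R),\quad R^2\le t-s\le2R^2 .
$$
\end{lem}

\begin{proof}
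The hypothesis is scale invariant, so we take $R=1$ and $s=0$. All constants in
this proof are absolute. Let $g(y,t)=G(y,t;\xi,0)$ for $0<t\le1$. Then
$$
\frac{\rm d}{{\rm d}t}\int|y|^2g\dd y=\int(4+2y\cdot v)g\dd y\le6k,
$$
and so $\int|y|^2g\dd y\le7k$. Put $a^2=14k$. At least half of the mass of $g$
lies in $B(a)$. Therefore the set
$$
W_t=\big\{y\in B(a):g(y,t)\ge(4\pi a^2)^{-1}\big\}
$$
carries mass at least $\frac14$. By Lemma \ref{lemA1}, $g\le N_1$ for
$t\ge\frac14$, and hence $|W_t|\ge(4N_1)^{-1}$ for these times. With
$\gamma(y)=(\pi a^2)^{-1}e^{-|y|^2/a^2}$, this gives
\begin{equation}\label{Wt}
\int_{W_t}\gamma\dd y\ge\frac1{Nk},\qquad \tfrac14\le t\le1 .
\end{equation}

For $0<\delta<1$ let $H=-\ln\frac{g+\delta}{N_1+1}\ge0$ and
$\overline H(t)=\int H\gamma\dd y$. Write $\|\cdot\|_\gamma$ for the norm of
$L^2(\gamma\dd y)$. We have $\cL H=-|\nabla H|^2$ and
$\int v\cdot\nabla\gamma\dd y=0$. Thus
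\begin{align*}
\frac{{\rm d}\overline H}{{\rm d}t}
&=-\|\nabla H\|_\gamma^2-\int\nabla H\cdot\nabla\gamma\dd y
-\frac2{a^2}\int(H-\overline H)(y\cdot v)\gamma\dd y\\
&\le-\|\nabla H\|_\gamma^2+\frac2a\|\nabla H\|_\gamma
+\frac17\|H-\overline H\|_\gamma
\le-\frac1{a^2}\|H-\overline H\|_\gamma^2+Nk ,
\end{align*}
where the last step uses Lemma \ref{lemA2}. On $W_t$ we have $H\le Nk$. By
\eqref{Wt},
$$
\frac{{\rm d}\overline H}{{\rm d}t}\le-\frac{(\overline H-Nk)_+^2}{Nk^2}+Nk,
\qquad\tfrac14\le t\le1.
$$
Consequently $\frac{\rm d}{{\rm d}t}\overline H\le-\overline H^2/(N_2k^2)$
whenever $\overline H\ge N_2k^{3/2}$, for a suitable $N_2$. Comparison with this
Riccati equation gives $\overline H(t)\le Nk^2$ for $\frac12\le t\le1$, whatever
the value of $\overline H(\frac14)$. Letting $\delta\to0$, we obtain
$$
\int\gamma\ln g(\cdot,t)\dd y\ge-Nk^2,\qquad\tfrac12\le t\le1.
$$
The same bound holds for the adjoint equation. Now let $1\le t\le2$. Since
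$\gamma\le1$, the semigroup property and Jensen's inequality give
\begin{equation*}
\ln G(y,t;\xi,0)\ge\int\gamma(z)\Big(\ln G(y,t;z,\tfrac t2)
+\ln G(z,\tfrac t2;\xi,0)\Big)\dd z\ge-Nk^2 .\qedhere
\end{equation*}
\end{proof}

\begin{lem}[decay of the oscillation]\label{lem22}
There is an absolute constant $N_3\ge1$ with the following property. Let
$k\ge1$ and $\Lambda=e^{N_3k^2}$. Let $v$ be admissible, with $|y\cdot v|\le k$
in $B(2\Lambda R)$. If $\cL\phi=0$ in $Q(t_0,\Lambda R)$, then
$$
\osc_{Q(t_0,R)}\phi\le(1-\Lambda^{-1})\osc_{Q(t_0,\Lambda R)}\phi .
$$
\end{lem}

\begin{proof}
Write $v=\nabla^\perp\psi$, where $\nabla^\perp=(-\partial_2,\partial_1)$. Let
$0\le\chi\le1$ be a radial cut-off function, equal to $1$ on $B(\Lambda R)$ and
supported in $B(2\Lambda R)$. Since
$y\cdot\nabla^\perp(\chi\psi)=\chi\,y\cdot v$, we may replace $v$ by
$\nabla^\perp(\chi\psi)$ and apply Lemma \ref{lem21}.

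Normalize $\phi$ so that its infimum and supremum in $Q(t_0,\Lambda R)$ are $0$
and $1$. Put $s=t_0-2R^2$. Replacing $\phi$ by $1-\phi$ if necessary, we have
$\int_{B(R)}\phi(s)\dd y\ge\frac\pi2R^2$. Define
$$
\hat\phi(y,t)=\int_{B(R)}G(y,t;\xi,s)\phi(\xi,s)\dd\xi,\qquad
b(y,t)=\frac{|y|^2+6k(t-s)}{\Lambda^2R^2}.
$$
Then $\cL b\ge0$, and $\hat\phi\le\phi+b$ on the parabolic boundary of
$B(\Lambda R)\times(s,t_0)$. By the maximum principle and Lemma \ref{lem21},
$$
\phi\ge e^{-Nk^2}-13k\Lambda^{-2}\ge\Lambda^{-1}\qquad\text{in }Q(t_0,R),
$$
provided that $N_3$ is large.
\end{proof}

Far from the origin, an admissible field is locally close to a shear flow. We
exploit this by applying Bernstein's method twice.

\begin{lem}[gradient estimate away from the origin]\label{lem23}
Let $v$ be admissible, and let $|\phi|\le1$ solve $\cL\phi=0$ in
$\R^2\times[t_0-T,t_0]$. If $T$ is large and $|y_0|\ge T^{1/4}$, then
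$|\nabla\phi(y_0,t_0)|\le NT^{-1/256}$.
\end{lem}

\begin{proof}
After a rotation, $y_0=(|y_0|,0)$. Put $\ell=T^{1/8}\le|y_0|^{1/2}$. If
$|y-y_0|\le\ell+1$, the identity $y_1v_1=y\cdot v-y_2v_2$ gives
$|v_1|\le N|y_0|^{-1/2}\le N\ell^{-1}$. We interpolate with the bound on
$\nabla^2v$ and use $\dv v=0$. This yields
\begin{equation}\label{shear}
|\partial_1v_1|+|\partial_2v_1|+|\partial_2v_2|\le N\ell^{-1/2}
\qquad\text{for }|y-y_0|\le\ell .
\end{equation}
By interior estimates, $|\nabla\phi|\le N$ for $t\ge t_0-\ell$.

Put $N_*=\|v\|_{L^\infty}+4$ and let $g=(\partial_i\phi)^2$, with $i=1$ or $2$.
Suppose that $\cL g\le\ve$ in the cylinder
$\{|y-y_*|\le N_*s,\ t_*-s\le t\le t_*\}$, where $s\ge1$ and
$t_*-s\ge t_0-\ell$. We claim that
\begin{equation}\label{bern}
g(y_*,t_*)\le Ns^{-1}+\ve s .
\end{equation}
Indeed, put $\sigma=t-t_*+s$ and $F=\sigma g+\phi^2-\ve s\sigma$. Then
$\cL F\le g-2|\nabla\phi|^2\le0$. Moreover $F\le1$ at $\sigma=0$, and $F\le Ns$
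on the lateral boundary. So $F$ is bounded above by the supersolution
$$
1+Ns\exp\Big(\sqrt{1+|y-y_*|^2}+(N_*-1)\sigma-N_*s\Big),
$$
whose value at $(y_*,t_*)$ is at most a constant. This proves \eqref{bern}.

We have
$\cL(\partial_i\phi)^2\le-2\,\partial_i\phi\,(\partial_iv\cdot\nabla\phi)$. For
$i=2$, the right side is at most $N\ell^{-1/2}$ by \eqref{shear}. Taking
$s=\ell^{1/4}$ in \eqref{bern}, we find
$$
|\partial_2\phi|\le N\ell^{-1/8}\qquad
\text{for }|y-y_0|\le\tfrac\ell2,\quad t\ge t_0-\tfrac\ell2 .
$$
In this smaller cylinder,
$\cL(\partial_1\phi)^2\le N\ell^{-1/2}+N|\partial_2\phi|\le N\ell^{-1/8}$.
Taking $s=\ell^{1/16}$ gives $|\partial_1\phi(y_0,t_0)|\le N\ell^{-1/32}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We may assume that $|\phi|\le1$ and, by interior estimates, that $T$ is large.
Fix $\tau<\tau'<1$. Let $k=\kappa(2\sqrt T)$ and $\Lambda=e^{N_3k^2}$. Since
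$\beta<\frac12$, we have $\Lambda=(\ln T)^{o(1)}$ as $T\to\infty$. Between the
radii $\sqrt T$ and $2T^{1/4}$, Lemma \ref{lem22} can be applied at least
$\ln T/(5\ln\Lambda)$ times. Hence
$$
\osc_{Q(t_0,2T^{1/4})}\phi\le2\exp\Big(-\frac{\ln T}{5\Lambda\ln\Lambda}\Big)
\le e^{-(\ln T)^{\tau'}} .
$$
Interior estimates give $|\nabla\phi(y,t_0)|\le Ne^{-(\ln T)^{\tau'}}$ for
$|y|\le T^{1/4}$. Lemma \ref{lem23} gives the same bound for all other $y$.
Interpolating with $|\nabla^3\phi(\cdot,t_0)|\le N$, we obtain \eqref{keyest}.
\end{proof}

\section{Local energy estimates}

In this section $\bm u$ satisfies the assumptions of Theorem \ref{thm1}, so $v$
is admissible. Constants may depend on $\bm u$, $K$ and $\beta$, and all radii
are large. The difference $\Pi(x+\bm e_3,t)-\Pi(x,t)$ is independent of $x$, and
it vanishes by \eqref{logp}. Thus $\Pi$ is periodic.

Let $u_h$ be the horizontal part of $\bm u$, and put
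$$
\cR=\overline{u_h'\otimes u_h'},\qquad f=\overline{(u^3)'\,u_h'},\qquad
\omega=\curl v,\qquad \D=\overline{|\nabla\bm u|^2}.
$$
Averaging \eqref{NS} in $x_3$, we get
\begin{gather}
\partial_tv+\dv(v\otimes v+\cR)-\Delta v+\nabla\bar\Pi=0,\qquad\dv v=0,
\label{veq}\\
\cL w=-\dv f,\qquad\cL\omega=-\curl\dv\cR .\label{weq}
\end{gather}
By the Poincar\'e inequality on $\T$,
\begin{equation}\label{poin}
|\cR|+|f|+\overline{|\bm u'|^2}\le N\D .
\end{equation}

We first identify the constant $c$. Let $w_n$ be the bounded solution of
$\cL w_n=0$ for $t>-n$ with $w_n(-n)=w(-n)$. By Proposition \ref{key},
$\nabla w_n$, $\nabla^2w_n$ and hence $\partial_tw_n$ tend to zero locally
uniformly. Along a subsequence, which we fix, $w_n$ converges locally uniformly
to a constant $c$.

Put $q=\overline{|\bm u-c\bm e_3|^2}$. For a function $g(y,t)$ let
$$
[g]_R=\sup_{t_0\le0}R^{-4}\iint_{Q(t_0,R)}|g|\dd y\dd t,
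$$
and define
\begin{gather*}
A(R)=\sup_{t\le0}R^{-2}\int_{B(R)}q\dd y,\qquad E(R)=R^2[\D]_R,\\
C(R)=[q]_R,\qquad \E(R)=A(R)+E(R).
\end{gather*}

\begin{lem}\label{lem31}
We have
\begin{equation}\label{energy}
\E(R)\le N(\ln R)^2\sum_{j\ge1}\Big(\min\big\{2^jC(2^jR),\,2^{-j}A(2^jR)\big\}
+\frac{E(2^jR)}{2^{4j}R}\Big).
\end{equation}
In particular, $\E(R)\le N(\ln R)^4$.
\end{lem}

\begin{proof}
Fix $t_0\le0$. Let $\chi(y,t)$ be a standard cut-off function, radial in $y$,
which equals $1$ on $Q(t_0,R)$ and vanishes for $|y|\ge2R$ and for
$t\le t_0-2R^2$. Let $I=(t_0-2R^2,t_0)$. The local energy identity for
$\bm u-c\bm e_3$, integrated in $x_3$, reads
\begin{align*}
\int q\chi(t_0)\dd y+2\int_I\!\int\D\chi\dd y\dd t
&=\int_I\!\int q\,(\partial_t\chi+\Delta\chi+v\cdot\nabla\chi)\dd y\dd t\\
&\quad+2\int_I\!\int\bar\Pi\,v\cdot\nabla\chi\dd y\dd t
+\int_I\!\int J\cdot\nabla\chi\dd y\dd t,
\end{align*}
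where
$$
J=\overline{\big(2(\bar{\bm u}-c\bm e_3)\cdot\bm u'+|\bm u'|^2+2\Pi'\big)u_h'}.
$$

By \eqref{adm}, the function $g=v\cdot\nabla\chi$ satisfies
$|g|\le NR^{-2}\ln R$. Hence the first integrand on the right is at most
$NR^{-2}(\ln R)\,q$, and it is supported in $B(2R)$.

The function $g$ also has mean zero, and $|\nabla g|\le N$. Let
$\zeta=\Delta^{-1}g$. We claim that
$$
|\nabla^2\zeta(y)|\le NR^{-2}(\ln R)^2(1+|y|/R)^{-3}.
$$
For $|y|\le4R$ this follows by splitting the singular integral at distance
$R^{-2}$. For $|y|>4R$ it follows from the zero mean of $g$. We test the equation
$-\Delta\bar\Pi=\dv\dv(v\otimes v+\cR)$ with $\zeta$, which is allowed by
\eqref{logp} and the decay of $\zeta$. Since $|v\otimes v+\cR|\le Nq$,
$$
\Big|\int\bar\Pi g\dd y\Big|\le NR^{-2}(\ln R)^2\int q\,(1+|y|/R)^{-3}\dd y .
$$

Finally, $-\Delta\Pi'=\dv\big((\bm u\cdot\nabla)\bm u\big)'$. Let
$\eta=(1+|y|^2/R^2)^{-3}$. By Lemma \ref{lemA3}, \eqref{poin} and the
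boundedness of $\bm u$,
$$
\int|J||\nabla\chi|\dd y\le NR^{-1}\int\D\,\eta\dd y .
$$

We now decompose $\R^2$ into dyadic annuli and use, for $j\ge1$,
\begin{gather*}
\int_I\!\int_{B(2^jR)}q\le
\min\big\{(2^jR)^4C(2^jR),\ 2R^2(2^jR)^2A(2^jR)\big\},\\
\int_I\!\int_{B(2^jR)}\D\le(2^jR)^2E(2^jR).
\end{gather*}
Dividing by $R^2$ and taking the supremum over $t_0$, we obtain \eqref{energy}.

Since $\bm u$ and $\nabla\bm u$ are bounded, $A(L)\le N$ and $E(L)\le NL^2$.
Then \eqref{energy} gives $\E(R)\le NR(\ln R)^2$. A second application gives
$\E(R)\le N(\ln R)^4$.
\end{proof}

By Lemma \ref{lem31}, the nonincreasing function
$$
S(R)=\sup_{L\ge R}\frac{\E(L)}{(\ln L)^4}
$$
is bounded. We will apply Proposition \ref{key} with $\tau=\frac12$, and we set
$$
m(\sigma)=\exp\big(-\sqrt{\ln(2+\sigma)}\,\big).
$$

\begin{lem}\label{lem32}
Let $t\le0$, and let $\phi_0\in C_c^\infty(B(R))$ satisfy
$\|\phi_0\|_{C^3}\le R^{-2}$. Put
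$\phi(y,\sigma)=\int\phi_0(\xi)G(\xi,t;y,t-\sigma)\dd\xi$ and
$P=R+\sqrt\sigma$. Then for all $\sigma>0$,
\begin{equation}\label{adj}
|\nabla\phi(y,\sigma)|+|\nabla^2\phi(y,\sigma)|
\le N\,m(\sigma)^{1/2}\,\frac{(\ln P)^4}{P^2}\Big(1+\frac{|y|}P\Big)^{-4}.
\end{equation}
\end{lem}

\begin{proof}
Fix $\sigma$, and put $D=P\ln P$ and $\varpi(y)=(1+|y|^2/D^2)^8$. From
\eqref{adm} and $\kappa(r)/(D^2+r^2)\le N\kappa(D)/D^2$ we get
$$
|\Delta\varpi^{\pm1}|+|v\cdot\nabla\varpi^{\pm1}|
\le N\kappa(D)D^{-2}\varpi^{\pm1}.
$$
Also $\kappa(D)\sigma\le ND^2$. By the maximum principle, over time intervals of
length at most $\sigma$ both $G$ and its adjoint map $\varpi^{\pm1}$ to a
function bounded by $N\varpi^{\pm1}$.

We claim that
\begin{equation}\label{tail}
|\phi(y,\sigma)|\le NP^{-2}\varpi(y)^{-1/2}.
\end{equation}
If $\sigma\le R^2$, this follows from $|\phi_0|\le NR^{-2}\varpi^{-1}$. If
$\sigma>R^2$ and $\xi\in B(R)$, we write
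$$
G(\xi,t;y,t-\sigma)=\int G(\xi,t;z,t-\tfrac\sigma2)\,
G(z,t-\tfrac\sigma2;y,t-\sigma)\dd z .
$$
On the set $\{z:\varpi(z)\ge\varpi(y)^{1/2}\}$, the second factor is at most
$N/\sigma$ by Lemma \ref{lemA1}, and the integral of the first is at most
$N\varpi(y)^{-1/2}$. On the complement, the first factor is at most $N/\sigma$,
and the integral of the second is at most
$\varpi(y)^{1/2}\cdot N\varpi(y)^{-1}$. This proves \eqref{tail}.

By local parabolic estimates, taken up to the initial time when $\sigma$ is
small, $\nabla\phi$ and $\nabla^2\phi$ obey the bound in \eqref{tail} too. For
$\sigma\ge4$, Proposition \ref{key} for the adjoint equation on
$[\frac\sigma2,\sigma]$ bounds them by $Nm(\sigma)P^{-2}$. For $\sigma<4$ this
last bound follows from the previous one. The geometric mean of the two bounds
gives \eqref{adj}.
\end{proof}

\begin{lem}\label{lem33}
There is a function $\Theta_R(t)\ge0$ with
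\begin{equation}\label{theta}
\sup_{t_0\le0}R^{-2}\int_{t_0-R^2}^{t_0}\Theta_R^2\dd t\le N\,m(R)^{1/2}S(R)^2
\end{equation}
such that, for every $\phi_0$ as in Lemma \ref{lem32} and every $t\le0$,
$$
\Big|\int(w(t)-c)\phi_0\dd y\Big|\le\Theta_R(t).
$$
If in addition $\int\phi_0\dd y=0$, then
$|\int\omega(t)\phi_0\dd y|\le\Theta_R(t)$.
\end{lem}

\begin{proof}
With $P=R+\sqrt\sigma$ and $N$ large, define
$$
\Theta_R(t)=N\int_0^\infty m(\sigma)^{1/2}\frac{(\ln P)^4}{P^2}
\int\D(y,t-\sigma)\Big(1+\frac{|y|}P\Big)^{-4}\dd y\dd\sigma .
$$
For $L\ge R$ and any interval $I\subset(-\infty,0]$ of length at most $4L^2$, a
dyadic decomposition gives
\begin{equation}\label{dy}
\int_I\!\int\D\,(1+|y|/L)^{-4}\dd y\dd t\le NL^2(\ln L)^4S(R).
\end{equation}
We split the range $\sigma\ge R$ into $[R,R^2]$ and the intervals
$[4^jR^2,4^{j+1}R^2]$, $j\ge0$. By \eqref{dy}, this range contributes to
$\Theta_R(t)$ at most
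$$
NS(R)\sum_{j\ge0}(j+\ln R)^8e^{-\frac12\sqrt{j+\ln R}}\le N\,m(R)^{1/4}S(R).
$$
The contribution of $\sigma\le R$ is at most $N(\ln R)^8S(R)$ for every $t$. By
Fubini's theorem and \eqref{dy}, its mean over a time interval of length $R^2$ is
at most $NR^{-1}(\ln R)^8S(R)$. So its mean square is at most
$NR^{-1}(\ln R)^{16}S(R)^2$. This proves \eqref{theta}.

Next we test the first equation of \eqref{weq} with the function $\phi$ of Lemma
\ref{lem32}. For $n>-t$,
$$
\int w(t)\phi_0\dd y=\int w_n(t)\phi_0\dd y
+\int_0^{t+n}\!\!\int f(y,t-\sigma)\cdot\nabla\phi(y,\sigma)\dd y\dd\sigma .
$$
Let $n\to\infty$ along the fixed subsequence, and use \eqref{poin} and
\eqref{adj}. This gives the bound for $w$. For $\omega$, the last integrand is
replaced by one bounded by $N|\cR||\nabla^2\phi|$. The term coming from time $-n$
tends to zero by Proposition \ref{key}, because $\omega$ is bounded and $\phi_0$
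has mean zero.
\end{proof}

Lemma \ref{lem33} is not yet strong enough to control $v$. For that purpose we
use the equation for the mean angular momentum. Let $V(r,t)$ and $s(r,t)$ be the
angular means of $v^\theta$ and of $v^rv^\theta+\cR^{r\theta}$. Put
$v^a=V\bm e_\theta$ and $\tilde v=v-v^a$. The angular mean of $v^r$ is zero, so
$v^a$ is the average of all rotated copies of $v$. The angular mean of the
azimuthal component of \eqref{veq} contains no pressure. It can be written as
\begin{equation}\label{va}
\partial_tv^a-\Delta v^a=-\dv\Sigma,\qquad
\Sigma=s\,(\bm e_r\otimes\bm e_\theta+\bm e_\theta\otimes\bm e_r).
\end{equation}

From now on $R^{-1/2}\le\ve\le\frac12$. We write $X\lesssim Y$ if
$X\le N(\ln R)^NY$ with $N$ independent of $R$ and $\ve$. We fix a radial
mollifier $\varrho$ supported in $B(1)$, and put
$\varrho_\ell=\ell^{-2}\varrho(\cdot/\ell)$ and $g_\ell=\varrho_\ell*g$. By the
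Poincar\'e inequality,
\begin{equation}\label{high}
\big[|g-g_{\ve R}|^2\big]_R\le N\ve^2E(2R)\lesssim\ve^2S(R)
\qquad\text{for }g=w,\ v,\ v^a .
\end{equation}

\begin{lem}\label{lem34}
We have $\big[|v|^2\big]_R\lesssim\ve^2S(R)+\ve^{-14}R^{-2}$.
\end{lem}

\begin{proof}
Write $v=\nabla^\perp\psi$, and let $\tilde\psi$ be $\psi$ minus its angular
mean. Then $\tilde v=\nabla^\perp\tilde\psi$. Since
$|\partial_\theta\psi|=|y\cdot v|$, we have $|\tilde\psi|\le2\pi\kappa(r)$. Let
$L\ge R$, and let $\chi$ be a cut-off function for $B(L)$ supported in $B(2L)$.
Then
$$
\int|\tilde v|^2\chi\dd y=-\int\tilde\psi\,\Delta\tilde\psi\,\chi\dd y
+\frac12\int\tilde\psi^2\Delta\chi\dd y
\le N\kappa(2L)\int_{B(2L)}|\omega|\dd y+N\kappa(2L)^2 .
$$
Averaging in time and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{vt}
\big[|\tilde v|^2\big]_L\le N(\ln L)^N\big(L^{-1}S(R)^{1/2}+L^{-2}\big).
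\end{equation}
The functions $v^rv^\theta$ and $v^r\tilde v^\theta$ have the same angular mean.
By \eqref{adm} and the boundedness of $v$,
$\big[|v^r|^2\big]_L\le NL^{-2}(\ln L)^3$. Together with \eqref{poin},
\eqref{vt} and $S\le N$, this gives
$$
[\Sigma]_L\le N(\ln L)^N\big(L^{-2}+L^{-3/2}S(R)^{1/4}\big).
$$

We apply Duhamel's formula to \eqref{va} on $(t-T,t)$. The term
$e^{T\Delta}v^a(t-T)$ vanishes at $y=0$, since $v^a$ is odd, and its gradient is
$O(T^{-1/2})$. So it tends to zero locally uniformly as $T\to\infty$. For
$y\in B(R)$ and $t\le0$, it follows that
\begin{align*}
|v^a_{\ve R}(y,t)|
&\le N\int_0^\infty\!\!\int
\frac{|\Sigma(\xi,t-\sigma)|}{(\ve R+\sqrt\sigma+|y-\xi|)^3}\dd\xi\dd\sigma\\
&\le N\ve^{-3}\sum_{j\ge0}2^jR\,[\Sigma]_{2^jR}
\lesssim\ve^{-3}\big(R^{-1}+R^{-1/2}S(R)^{1/4}\big).
\end{align*}
Combining this with \eqref{high} and \eqref{vt}, we arrive at
$$
\big[|v|^2\big]_R\lesssim\ve^2S(R)+\ve^{-6}\big(R^{-2}+R^{-1}S(R)^{1/2}\big).
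$$
Young's inequality finishes the proof.
\end{proof}

\section{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
Step 1. Two basic inequalities. For $y\in B(R)$, the function
$\varrho_{\ve R}(y-\cdot)$ is $N\ve^{-2}$ times a test function allowed in Lemma
\ref{lem33} at radius $2R$. Thus
$|w_{\ve R}(y,t)-c|\le N\ve^{-2}\Theta_{2R}(t)$. Since
$q=|v|^2+|w-c|^2+\overline{|\bm u'|^2}$, we deduce from \eqref{poin},
\eqref{theta}, \eqref{high} and $S\le N$ that
\begin{equation}\label{C}
C(R)\lesssim\big(\ve^2+\ve^{-4}m(R)^{1/2}\big)S(R)+\big[|v|^2\big]_R .
\end{equation}
In \eqref{energy}, we use the first entry of the minimum when $2^j\le2/\ve$ and
the second entry otherwise. As $R^{-1}\le\ve$, this gives
\begin{equation}\label{E}
\E(R)\lesssim\ve S(R)+\ve^{-1}\sup_{R\le L\le2R/\ve}C(L).
\end{equation}

Step 2. Logarithmic growth of the energy. We insert \eqref{C} and Lemma
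\ref{lem34}, at the radii $L$ and with the same $\ve$, into \eqref{E}. For some
$N_4$ independent of $R$ and $\ve$,
$$
\E(R)\le N_4(\ln R)^{N_4}\Big(\big(\ve+\ve^{-5}m(R)^{1/2}\big)S(R)
+\ve^{-15}R^{-2}\Big).
$$
Choose $\ve=(\ln R)^{-N_4-1}$. The function $m(R)$ decays faster than any power
of $\ln R$. Hence, for all large $R$,
$$
\frac{\E(R)}{(\ln R)^4}\le\frac12S(R)+N(\ln R)^NR^{-2}.
$$
We take the supremum over all radii not smaller than $R$. Since $S$ is finite and
nonincreasing, we conclude that
\begin{equation}\label{S}
S(R)\lesssim R^{-2}.
\end{equation}

Step 3. Vanishing of the energy. Let $\ve\in[R^{-1/2},\frac12]$ be arbitrary
again, and put $\ell=\ve R$ and $L=R/\ve$. On $B(R)$ we write
$$
v=(v-v_\ell)+(v_\ell-v_L)+v_L .
$$
By \eqref{high} and \eqref{S}, $\big[|v-v_\ell|^2\big]_R\lesssim\ve^2R^{-2}$. By
\eqref{S} at radius $2L$,
$$
|v_L|^2\le NA(2L)\lesssim L^{-2}=\ve^2R^{-2}\qquad\text{on }B(R).
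$$
For the middle term, let $\zeta$ be the radial solution of
$\Delta\zeta=\varrho_\ell-\varrho_L$ supported in $\overline{B(L)}$. It satisfies
$\|\nabla\zeta\|_{C^3}\le N/\ell$. Since $\Delta v=\nabla^\perp\omega$, we have
$v_\ell-v_L=\nabla^\perp\zeta*\omega$. The kernel has mean zero, so Lemma
\ref{lem33} gives
$$
|v_\ell-v_L|\le NL^2\ell^{-1}\Theta_{2L}(t)\qquad\text{on }B(R).
$$
By \eqref{theta} and \eqref{S},
$$
\big[|v_\ell-v_L|^2\big]_R\le N\frac{L^4}{\ell^2}\,\frac{L^2}{R^2}\,
m(R)^{1/2}S(R)^2\lesssim\ve^{-8}m(R)^{1/2}R^{-2}.
$$
Now \eqref{C} gives $C(R)\lesssim\big(\ve^2+\ve^{-8}m(R)^{1/2}\big)R^{-2}$.
Inserting this into \eqref{E}, we find a constant $N_5$ such that
$$
\sup_{t\le0}\int_{B(R)}q\dd y\le R^2\E(R)
\le N_5(\ln R)^{N_5}\big(\ve+\ve^{-9}m(R)^{1/2}\big).
$$
With $\ve=(\ln R)^{-N_5-1}$, the right side tends to zero as $R\to\infty$. The
left side is nondecreasing in $R$. Hence $q\equiv0$, that is,
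$\bm u\equiv c\bm e_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
In each case $\bm u$ is periodic in $x_3$, and we rescale the period to $1$. In
cases (1) and (2), integrating \eqref{sym} in $x_3$ shows that $\bar{\bm u}$ is
axisymmetric. So in all three cases $v^r$ or $v^\theta$ is independent of
$\theta$. If $v^r$ is, then it vanishes, since its angular mean is zero. If
$v^\theta$ is, then $\dv v=0$ gives $\partial_r(rv^r)=0$, and again $v^r=0$. Thus
\eqref{hyp} holds, and Theorem \ref{thm1} applies.
\end{proof}

The last proof is a compactness argument for the decay of an excess, in the
manner of M.~Avellaneda and F.~Lin \cite{AL}. It does not use Proposition
\ref{key}.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\mathcal Q(R)=Q(0,R)\times\T$, and let $\mathcal K$ be the space of rigid
motions $a\,r\bm e_\theta+b\,\bm e_3$ with $a,b\in\R$. Define
\begin{gather*}
F(R)=\min_{\bm k\in\mathcal K}R^{-6}\int_{\mathcal Q(R)}|\bm u-\bm k|^2,\qquad
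F^*(R)=\sup_{L\ge R}F(L),\\
\delta(R)=\sup_{L\ge R}\frac1L\sup_{\mathcal Q(L)}|\bm u| .
\end{gather*}
Then $F^*(R)\le N\delta(R)^2\to0$. Let $\bm k_R$ be the minimizer and
$\bm g=\bm u-\bm k_R$. With $\delta=\delta(R)$, we have
\begin{equation}\label{size}
|\nabla\bm k_R|\le N\delta,\qquad |\bm u|+|\bm g|\le N\delta\,(R+|y|)
\quad\text{for }-4R^2<t<0 .
\end{equation}
Comparing the minimizers at consecutive dyadic radii, we also get
\begin{equation}\label{camp}
\int_{\mathcal Q(2^jR)}|\bm g|^2\le N(1+j)^2(2^jR)^6F^*(R),\qquad j\ge0 .
\end{equation}

Step 1. Energy estimate. Let $\eta=(1+|y|^2/R^2)^{-n}$. Here $n\ge4$ is fixed so
large that, by the polynomial growth assumption, all integrals below converge.
The field $\bm k_R$ is a steady solution with a radial pressure, and
$\nabla\bm k_R$ is antisymmetric. Since $v^r=0$, we have
$\bar{\bm u}\cdot\nabla\eta=\bm k_R\cdot\nabla\eta=0$. The energy identity for
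$\bm g$ on $\R^2\times\T$ is therefore
$$
\frac12\frac{\rm d}{{\rm d}t}\int|\bm g|^2\eta+\int|\nabla\bm g|^2\eta
=\frac12\int|\bm g|^2\Delta\eta
+\int\Big(\bar{\bm g}\cdot\bm u'+\frac12|\bm u'|^2+\Pi'\Big)\bm u'\cdot\nabla\eta .
$$
Note that $\bm u'=\bm g'$ and $|\nabla\eta|\le N\eta/(R+|y|)$. We have
$-\Delta\Pi'=\dv\bm h$, where
$$
\bm h=(\bar{\bm u}\cdot\nabla)\bm u'+(\bm u'\cdot\nabla)\bar{\bm u}
+\big((\bm u'\cdot\nabla)\bm u'\big)' .
$$
By \eqref{size} and the Poincar\'e inequality on $\T$,
$\|\bm h\|_{L^2(\T)}\le N\delta(R+|y|)\|\nabla\bm g\|_{L^2(\T)}$. We apply Lemma
\ref{lemA3} with the weight $\eta/(R^2+|y|^2)$. It follows that the last integral
in the energy identity is at most $N\delta\int|\nabla\bm g|^2\eta$, and for large
$R$ it can be absorbed. A cut-off in time and \eqref{camp} now give
\begin{equation}\label{cacc}
\int_{\mathcal Q(R)}|\nabla\bm g|^2\le NR^4F^*(R).
\end{equation}

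Step 2. Decay of the excess. We claim that there is $\lambda\in(0,\frac12)$ such
that
\begin{equation}\label{decay}
F(\lambda R)\le\tfrac12F^*(R)\qquad\text{for all large }R .
\end{equation}
If $F^*(R)=0$, then $\bm u\in\mathcal K$ and there is nothing to prove. Fix
$\lambda$, and suppose that \eqref{decay} fails along a sequence $R_i\to\infty$.

Here $v=v^a$, $v^r=0$ and $v\cdot\nabla w=0$. So \eqref{va} and the first
equation of \eqref{weq} show that
$\partial_t\bar{\bm g}-\Delta\bar{\bm g}=\dv Z$ with
$|Z|\le N\overline{|\bm u'|^2}$. Let $\mu_i=F^*(R_i)^{1/2}\to0$ and
$$
\bm g_i(y,t)=(\mu_iR_i)^{-1}(\bar{\bm u}-\bm k_{R_i})(R_iy,R_i^2t).
$$
By \eqref{camp} and \eqref{cacc}, the fields $\bm g_i$ are bounded in
$L^2(-1,0;H^1(B(1)))$. They satisfy $\partial_t\bm g_i-\Delta\bm g_i=\dv Z_i$
with $\|Z_i\|_{L^1(Q(0,1))}\le N\mu_i$. By the Aubin--Lions lemma
\cite[Corollary 4]{Sim}, a subsequence converges in $L^2(Q(0,1))$ to a caloric
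field $\bm g_\infty$ of norm at most $1$.

The limit is axisymmetric and has no radial component. Hence its first-order
Taylor polynomial in $y$ at $(0,0)$, call it $\bm k$, belongs to $\mathcal K$.
Interior estimates for the heat equation give
$$
\lambda^{-6}\iint_{Q(0,\lambda)}|\bm g_\infty-\bm k|^2\dd y\dd t\le N_6\lambda^2
$$
with an absolute constant $N_6$. By \eqref{cacc} and the Poincar\'e inequality,
$\bm u'$ contributes at most $N\lambda^{-6}R_i^{-2}\mu_i^2$ to $F(\lambda R_i)$.
Along the subsequence, therefore,
$\limsup F(\lambda R_i)/F^*(R_i)\le N_6\lambda^2$. This is a contradiction if
$N_6\lambda^2<\frac12$, and \eqref{decay} is proved.

Taking the supremum in \eqref{decay}, we get
$F^*(R)\le F^*(\lambda R)\le\frac12F^*(R)$ for large $R$. Thus $F^*(R)=0$ and
$\bm u=a\,r\bm e_\theta+b\,\bm e_3$. By \eqref{sub}, $a=0$.
\end{proof}

\appendix
\section{}

\begin{lem}[Nash's upper bound, see \cite{Nash,CL}]\label{lemA1}
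Let $v$ be a smooth, bounded, divergence-free drift on $\R^2$. The fundamental
solution of $\partial_t+v\cdot\nabla-\Delta$ satisfies
$0\le G(y,t;\xi,s)\le N(t-s)^{-1}$, where $N$ is an absolute constant.
\end{lem}

\begin{lem}[Gaussian Poincar\'e inequality]\label{lemA2}
Let $\gamma(y)=(\pi a^2)^{-1}e^{-|y|^2/a^2}$ on $\R^2$. For every Lipschitz
function $H$,
$$
\int\Big|H-\int H\gamma\Big|^2\gamma\dd y
\le\frac{a^2}2\int|\nabla H|^2\gamma\dd y .
$$
\end{lem}

This classical inequality follows by expanding $H$ in Hermite polynomials.

\begin{lem}[weighted pressure estimate]\label{lemA3}
There are absolute constants $\ve_0>0$ and $N$ with the following property. Let
$\eta>0$ be a smooth function of $y$ with $|\nabla\eta|\le\ve_0\eta$. Let $p$ and
$\bm h$ be smooth on $\R^2\times\T$, with $\bar p=0$, $-\Delta p=\dv\bm h$ and
$\int p^2\eta<\infty$. Then
$$
\int p^2\eta\le N\int|\bm h|^2\eta .
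$$
\end{lem}

\begin{proof}
Let $0\le\chi\le1$ be a cut-off function for $B(L)$ with $|\nabla\chi|\le N/L$.
Testing the equation with $p\eta\chi^2$ gives
$$
\int|\nabla p|^2\eta\chi^2\le N\int|\bm h|^2\eta+N\ve_0^2\int p^2\eta\chi^2
+NL^{-2}\int p^2\eta .
$$
Since $\bar p=0$, the left side is at least $4\pi^2\int p^2\eta\chi^2$. We choose
$\ve_0$ small, absorb the middle term, and let $L\to\infty$.
\end{proof}

\end{document}
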